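\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,lmodern,enumerate}
\usepackage[T1]{fontenc}
\usepackage[top=3cm,bottom=2.5cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dil}{dil}

\begin{document}

\title[Asymptotics of nilpotent Lie groups of higher step]
{Asymptotics of Riemannian Lie groups\\ with higher nilpotency step}
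\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare a left-invariant Riemannian or sub-Riemannian metric $d$ on a simply connected nilpotent Lie group of step $s\ge3$ with its canonical asymptotic metric $d_\infty$. For every odd $s$, and for $s=4,6$, we determine the optimal exponent in the estimate $d_\infty-d=O(d^{\alpha})$. It equals $1/3$ up to step $6$. For all $s$, the optimal exponent satisfies $1/(1-\alpha)=\kappa\log s+O(1)$ with $\kappa=0.373\ldots$, whereas earlier estimates give $\alpha=1-1/s$. We solve the same problem for arbitrary pairs of asymptotic sub-Riemannian metrics. We also exhibit a $3$-step Riemannian Lie group that is not roughly isometric to its asymptotic cone, and we compute its rate of convergence to the cone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Pansu \cite{Pansu}, a simply connected nilpotent Lie group with a left-invariant Riemannian metric looks like a sub-Riemannian Carnot group when seen from far away. One reason is that long geodesics gain little by moving in the directions of the commutator subgroup. This paper measures how much they gain.

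We work with left-invariant sub-Riemannian metrics, which include the Riemannian ones. To each such metric $d$, Le Donne, Nalon, Nicolussi Golo, and Ryoo \cite{LNNR} associate the \emph{canonical asymptotic metric} $d_\infty\ge d$, in which only the horizontal directions orthogonal to the commutator subgroup are allowed; see Section~\ref{sec:metrics}. When these directions form the first layer of a stratification, $d_\infty$ is a Carnot metric and realizes the asymptotic cone of $d$.

The main theorem of \cite{LNNR} states that $d_\infty^2-d^2$ is bounded in step $2$. The same paper shows that $d_\infty-d$ can be as large as $d^{1/6}$ in the Engel group, which has step $3$. In step $s$, the best general bound for the difference between $d$ and the metric of its asymptotic cone is $O(d^{1-1/s})$; see Breuillard--Le Donne \cite{BL} and Le Donne--Nicolussi Golo--Tettamanti \cite{LNT}. The latter paper refines the exponent by means of two algebraic invariants, but for Riemannian metrics the refined exponent is still $1-1/s$.

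Our first result gives the true exponent. For $s\ge3$, define
\begin{equation}\label{eq:theta}
\theta(s)\coloneqq 1+\max\sum_{i=1}^n\frac{k_i-2k_{i-1}}{k_i-1},
\qquad
\alpha(s)\coloneqq\frac{2\theta(s)-1}{2\theta(s)+1},
\end{equation}
where the maximum is over all $n\ge0$ and all chains of \emph{odd} integers $3=k_0<\dots<k_n\le s$ with $k_i>2k_{i-1}$.

\begin{theorem}\label{thm:main}
Let $s\ge3$ be odd, or let $s\in\{4,6\}$.
\begin{enumerate}[(i)]
\item Let $d$ be a left-invariant sub-Riemannian metric on a simply connected nilpotent Lie group $G$ of step at most $s$. Then there is $C>0$ such that
\[
0\le d_\infty(p,q)-d(p,q)\le C\,(1+d(p,q))^{\alpha(s)}\quad\text{for all }p,q\in G.
\]
\item On the free nilpotent Lie group of rank $3$ and step $s$ there are a left-invariant Riemannian metric $d$, for which $d_\infty$ is a Carnot metric, a constant $c>0$, and points $p$ with $d(e,p)$ arbitrarily large such that
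\[
d_\infty(e,p)-d(e,p)\ge c\,d(e,p)^{\alpha(s)}.
\]
\end{enumerate}
\end{theorem}

Explicitly (see Lemma~\ref{lem:values}),
\[
\alpha(s)=\frac13\quad\text{for }3\le s\le6,
\qquad
\alpha(s)=\frac{3s-13}{5s-15}\quad\text{for odd $s$ with }7\le s\le33,
\]
and
\begin{equation}\label{eq:log}
\alpha(s)=1-\frac1{\kappa\log s+O(1)},
\qquad
\kappa\coloneqq\max_{q>2}\frac{1-2/q}{\log q}=0.373\ldots
\end{equation}
For even $s\ge8$ we do not determine the optimal exponent exactly. By Theorem~\ref{thm:main} it lies between $\alpha(s-1)$ and $\alpha(s+1)$, which differ by $O(1/s)$. In particular, it obeys \eqref{eq:log} as well.

Two metrics are \emph{asymptotic} if their ratio tends to $1$ at infinity. In step $2$, asymptotic sub-Riemannian metrics are at bounded distance \cite[Theorem~1.2]{LNNR}. In higher step, the number $\theta(s)$ governs this problem too.

\begin{theorem}\label{thm:pairs}
Let $s$ and $G$ be as in Theorem~\ref{thm:main}(i), and let $\theta=\theta(s)$. If $d$ and $d'$ are asymptotic left-invariant sub-Riemannian metrics on $G$, then there is $C>0$ such that
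\[
|d(p,q)-d'(p,q)|\le C\,(1+d(p,q))^{\theta/(\theta+1)}\quad\text{for all }p,q\in G.
\]
This order of growth is attained by two Carnot metrics on the free nilpotent Lie group of rank $3$ and step $s$.
\end{theorem}

Both theorems compare metrics that are invariant under the same group law. For stratifiable groups they therefore improve the error term in the volume growth of balls; see Corollary~\ref{cor:volume}. If $G$ is not stratifiable, its asymptotic cone has a different group law, and we make no claim about the distance to the cone.

In analogy with a conjecture of Burago and Margulis, one may ask whether every simply connected nilpotent Riemannian Lie group is at bounded distance from its asymptotic cone. The answer is positive in step $2$ \cite{LNNR}, although the Finsler version is false \cite{BL}. The Engel example of \cite{LNNR} only concerns the identity map between $d$ and $d_\infty$. Our next result excludes all maps.

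\begin{theorem}\label{thm:GH}
There is a left-invariant Riemannian metric $d$ on a $6$-dimensional, $3$-step Carnot group $H$, with asymptotic cone $(H,d_\infty)$, such that for some $C\ge1$ and all large $r$
\[
C^{-1}r^{-2/3}\le d_{GH}\Big(\big(B(r),\tfrac1r d\big),\big(B_\infty(1),d_\infty\big)\Big)\le Cr^{-2/3}.
\]
Here $B$ and $B_\infty$ denote closed balls centered at the identity. Moreover, there is no rough isometry between $(H,d_\infty)$ and $(H,d)$.
\end{theorem}

To prove the upper bounds, we remove the vertical part of a geodesic one layer of the lower central series at a time. For the second layer we adapt the perturbation technique of \cite[Lemma~3.1]{LNNR}. For the $k$-th layer, $k\ge3$, we cut the curve into pieces and replace the vertical motion on each piece by boundedly many loops. These are chosen by Carath\'eodory's theorem, as in the construction of cubature formulas; compare \cite{LV}. The remaining error is quadratic, so it lies in the layers of index at least $2k$. This doubling explains the logarithm in \eqref{eq:log}.

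The exact exponent requires two more steps. First, along a nearly straight curve, the errors in even layers can be almost entirely cancelled. This is a quantitative relative of the distinction between good and bad brackets in control theory \cite{Sussmann}. Second, a coarse version of our estimate forces geodesics to be nearly straight, on average, at the relevant scales. A regularity estimate of this nature, with an exponent of order $1/s$, is due to Lokutsievskiy and Zelikin \cite{LZ}; we need and prove one with an exponent of order $1/\log s$. The lower bounds come from iterating the sign obstruction of the Engel group that is used in \cite{Bodart,LNNR}.

Section~\ref{sec:prelim} fixes the notation and collects the properties of the exponents. Section~\ref{sec:main} contains the proofs of the upper bounds. In Section~\ref{sec:sharp} we discuss volume growth, prove the lower bounds, and establish Theorem~\ref{thm:GH}.

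\section{Preliminaries}\label{sec:prelim}

\subsection{Sub-Riemannian metrics and asymptotic metrics}\label{sec:metrics}
Throughout, $s$ is as in Theorem~\ref{thm:main}, $\theta=\theta(s)$, and $\alpha=\alpha(s)$. Let $G$ be a simply connected nilpotent Lie group of step at most $s$, with identity $e$, Lie algebra $\g$, and lower central series $\g^1=\g$, $\g^{j+1}=[\g,\g^j]$.

A subspace $\Delta\subseteq\g$ that generates $\g$, together with an inner product on $\Delta$, defines a left-invariant sub-Riemannian metric $d$. This metric is proper and geodesic, and it induces the manifold topology. Let $V$ be the orthogonal complement of $\Delta\cap\g^2$ in $\Delta$. Then $\g=V\oplus\g^2$, so $V$ generates $\g$. The \emph{canonical asymptotic metric} $d_\infty$ is the sub-Riemannian metric defined by $V$ with the restricted inner product. Clearly $d\le d_\infty$.

The norm induced on $\g/\g^2\cong V$ is the \emph{abelianization norm} of $d$. Two left-invariant sub-Riemannian metrics on $G$ are asymptotic if and only if their abelianization norms agree \cite[Proposition~3]{BL}.

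Extend the inner product to $\g$ so that $V\perp\g^2$, and let $V_j$ be the orthogonal complement of $\g^{j+1}$ in $\g^j$. Thus $V_1=V$. We write $x_j$ for the component of $x\in\g$ in the \emph{layer} $V_j$. We shall use Guivarc'h's estimate \cite{Guivarch}:
\begin{equation}\label{eq:guivarch}
d_\infty(e,\exp x)\le C\big(1+\max_j|x_j|^{1/j}\big)\quad\text{for all }x\in\g.
\end{equation}
The constants implicit in $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on $s$, on the group and its metrics, and on the constants implicit in the hypotheses of the statement at hand.

\subsection{Controls and rescaled norms}
A \emph{control} is a function $u\in L^1(I,\g)$ on a compact interval $I$. We denote by $\gamma_u$ the curve starting at $e$ with $\dot\gamma_u=\de L_{\gamma_u}(u)$, and by $\End(u)$ its endpoint. To \emph{insert} $z\in\g$ at time $t$ means to interrupt the control at $t$, run the constant control $z$ for one unit of time, and then resume. The \emph{excess} of $u$ on an interval $J\subseteq I$ is
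\[
\exc(J)\coloneqq\int_J|u_1|-\Big|\int_Ju_1\Big|.
\]
It is nonnegative, continuous in the endpoints of $J$, superadditive on adjacent intervals, and invariant under reparametrization of the curve.

For $\tau\ge1$ we set
\[
\|x\|_\tau\coloneqq\sum_j\tau^{-j}|x_j|.
\]
Since $[V_i,V_j]\subseteq\g^{i+j}$, we have $\|[x,y]\|_\tau\lesssim\|x\|_\tau\|y\|_\tau$, uniformly in $\tau\ge1$. For the same reason, if $z$ is an iterated bracket of vectors $x^i\in V_{j_i}$ and $j=\sum_i j_i$, then
\begin{equation}\label{eq:graded}
\|z-z_j\|_\tau\lesssim\tau^{-1}\prod_i\|x^i\|_\tau.
\end{equation}

\begin{lemma}\label{lem:calculus}
Let $\tau\ge1$, let $u,v$ be controls on the same interval, and put $A_t\coloneqq\Ad_{\gamma_v(t)}$.
\begin{enumerate}[(i)]
\item We have $\End(v+u)=\End(t\mapsto A_tu(t))\End(v)$. Inserting $z^1,\dots,z^n$ in $v$ at times $t_1\le\dots\le t_n$ gives the endpoint $\exp(A_{t_1}z^1)\cdots\exp(A_{t_n}z^n)\End(v)$.
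\item If $u$ takes values in $\g^k$ and $m\coloneqq\int\|u\|_\tau\lesssim1$, then
\[
\log\End(u)=\int u+\frac12\iint_{t<t'}[u(t),u(t')]+R,
\qquad R\in\g^{3k},\quad\|R\|_\tau\lesssim m^3.
\]
\item If $\int\|u\|_\tau+\int\|v\|_\tau\lesssim1$, then, in the operator norm of $\|\cdot\|_\tau$, we have $\|A_t\|\lesssim1$ and $\|A_t-\Ad_{\gamma_u(t)}\|\lesssim\int\|u-v\|_\tau$.
\item If $\|x\|_\tau+\|y\|_\tau\lesssim1$ and $x-y\in\g^j$, then $\exp x=\exp z\exp y$ with $z\in\g^j$ and $\|z\|_\tau\lesssim\|x-y\|_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first formula in (i) follows by differentiating $\gamma_{v+u}\gamma_v^{-1}$, and the second is a special case. By the Chen--Strichartz formula \cite{Strichartz}, $\log\End(u)$ is a sum of $s$ terms, the $n$-th being a universal linear combination of integrals over $\{t_1<\dots<t_n\}$ of iterated brackets of $u(t_1),\dots,u(t_n)$. The first two terms are those displayed in (ii), which proves (ii). For (iii), apply Gr\"onwall's lemma to $\dot A_t=A_t\ad_{v(t)}$. In (iv), the Baker--Campbell--Hausdorff formula expresses $z$ as a Lie polynomial in $y$ and $x-y$, each monomial of which contains $x-y$.
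\end{proof}

\subsection{The exponents}

\begin{lemma}\label{lem:values}
We have $\theta(s)=1$ for $s\le6$, and $\theta(s)=2-\frac5{s-1}$ for odd $s$ with $7\le s\le33$. Moreover, $\theta(s)=\kappa\log s+O(1)$, and $0\le\theta(s+2)-\theta(s)\le\frac2{s+1}$ for odd $s$.
\end{lemma}

\begin{proof}
For $s\le6$ only $n=0$ is possible in \eqref{eq:theta}. If $n\ge2$ and $k_2\le33$, deleting $k_1$ changes the sum by
\[
\frac5{k_1-1}+\frac{2k_1-6}{k_2-1}-1\ge\frac{(k_1-9)(k_1-11)}{16(k_1-1)}\ge0,
\]
because $k_1$ is odd. Hence the chain $(3,s)$ is optimal for odd $s$ with $7\le s\le33$.

The $i$-th term in \eqref{eq:theta} is at most
\[
1-\frac{2k_{i-1}}{k_i}+\frac1{k_i-1}\le\kappa\log\frac{k_i}{k_{i-1}}+\frac1{k_i-1}.
\]
Since the $k_i$ grow at least geometrically, $\theta(s)\le\kappa\log s+O(1)$. Conversely, let $q$ attain the maximum in \eqref{eq:log}, and let $k_i$ be the least odd integer with $k_i\ge qk_{i-1}$. Then $k_n=O(q^n)$ and each term is at least $1-2/q=\kappa\log q$. This gives the opposite inequality.

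Finally, consider a chain with $k_n=s+2$. If $s>2k_{n-1}$, replacing $k_n$ by $s$ lowers the sum by at most $2/(s+1)$. Otherwise the last term equals $1/(s+1)$, and we delete $k_n$.
\end{proof}

With $s$ fixed, define $\theta_k$ for $k\ge3$ by the descending recursion
\begin{equation}\label{eq:recursion}
\theta_k\coloneqq\max\Big(\{1\}\cup\Big\{\theta_j+\frac{j-2k}{j-1}\ :\ j\text{ odd},\ 2k<j\le s\Big\}\Big),
\end{equation}
so that $\theta_3=\theta$. We shall run our construction with two systems of exponents $(\vartheta_k,\eps_k)_{3\le k\le s}$:
\begin{itemize}
\item the \emph{coarse system}, where $\vartheta_k=\theta_k+1/k$ and $\eps_k=0$;
\item the \emph{sharp system}, where $\vartheta_k=\theta_k$, and $\eps_k=1/(2k+3)$ if $4k+5\le s$, while $\eps_k=0$ otherwise.
\end{itemize}

\begin{lemma}\label{lem:exponents}
Both systems have the following properties.
\begin{enumerate}[(i)]
\item $\vartheta_3\ge\vartheta_4\ge\dots\ge\vartheta_s\ge1$.
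\item For $2k\le j\le s$, the number $(j-1)(\vartheta_k-\vartheta_j)$ is at least $j-2k$ if $j$ is odd, and at least $j-2k-\eps_k$ if $j$ is even.
\item $2\eps_k(\theta+4/3)\le\vartheta_k-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (i) is clear from \eqref{eq:recursion}. Suppose that $\theta_k>1$, and let $j$ attain the maximum in \eqref{eq:recursion}. Then $\theta_{k+1}\ge\theta_k-\frac2{j-1}$: this follows from \eqref{eq:recursion} if $j>2k+2$, and from $\theta_{k+1}\ge\theta_j$ if $j=2k+1$. For $k\ge4$ we also have $\theta_{k-1}\ge\theta_k+\frac2{j-1}$. Therefore
\begin{equation}\label{eq:convex}
\theta_k-\theta_{k+1}\le1/k\quad(k\ge3),
\qquad
2\theta_k\le\theta_{k-1}+\theta_{k+1}\quad(k\ge4),
\end{equation}
and these inequalities are trivial when $\theta_k=1$.

We prove (ii) for the sharp system. It is clear if $j$ is odd or $j=2k$. Let $j\ge2k+2$ be even. Then $j\ge8$, so $s$ is odd and $j+1\le s$. If $s<4k+5$, then $\theta_j=\theta_{j+1}=1$, and hence
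\[
\theta_k-\theta_j\ge\frac{j+1-2k}{j}\ge\frac{j-2k}{j-1}.
\]
Otherwise, we average the inequalities for the odd indices $j\pm1$ and use \eqref{eq:convex}:
\[
(j-1)(\theta_k-\theta_j)\ge\frac{j-1}2\Big(\frac{j-1-2k}{j-2}+\frac{j+1-2k}{j}\Big)=j-2k-\frac{2k-1}{j(j-2)}.
\]
This suffices, since $j(j-2)\ge4k(k+1)\ge(2k-1)(2k+3)$. Property (ii) for the coarse system follows, because $(j-1)(1/k-1/j)\ge(j-1)/j\ge1/(2k+3)$.

In (iii) we only need to consider the sharp system with $4k+5\le s$. Taking $j=4k+5$ in \eqref{eq:recursion} gives $\theta_k-1\ge\frac{2k+5}{4k+4}$, while \eqref{eq:convex} gives $\theta\le\theta_k+\frac{k-3}3$. Thus, for $k\ge3$,
\[
(2k+3)(\theta_k-1)-2\theta-\frac83\ge\frac{(2k+1)(2k+5)}{4k+4}-\frac{2k+8}3=\frac{4k^2-4k-17}{12(k+1)}>0.\qedhere
\]
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Vertical variations}
We begin with the second layer. The idea of superposing more loops than there are linear constraints comes from \cite[Lemma~3.1]{LNNR}. Here we impose the constraints in all layers, so that the error left in $\g^3$ is quadratic in the perturbation.

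\begin{lemma}[Second layer]\label{lem:second}
Let $\sigma\ge1$, and let $u$ be a control on an interval $I$ with $\sigma\le|I|\le2\sigma$. Assume that $|u_1|\le1$ and $m\coloneqq\int\|u-u_1\|_\sigma\lesssim1$. Then there are $v\in L^2(I,V)$ and $z\in\g^3$ such that $\End(u)=\exp(z)\End(u_1+v)$ and
\[
\int v=0,\qquad\int|u_1+v|^2\le\int|u_1|^2+O(m\sigma),\qquad\|z\|_\sigma\lesssim m.
\]
\end{lemma}

\begin{proof}
Fix $x^i,y^i\in V$, $1\le i\le n$, whose brackets $[x^i,y^i]$ project to a basis of $\g^2/\g^3$. After interchanging $x^i$ and $y^i$ where needed, we have
\[
\int u_2=\sum_ia_i[x^i,y^i]\pmod{\g^3},\qquad0\le a_i\lesssim m\sigma^2.
\]
Cut $I$ into equal intervals $J_{ih}$, with $1\le i\le n$ and $1\le h\le\dim G+2$. Let $v^{ih}$ vanish outside $J_{ih}$, and let it be on $J_{ih}$ the velocity of the loop $\phi\mapsto x^i\cos\phi+y^i\sin\phi$, run once at constant angular speed. Then
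\[
\int v^{ih}=0,\qquad\int|v^{ih}|^2\lesssim\frac1\sigma,\qquad\frac12\iint_{t<t'}[v^{ih}(t),v^{ih}(t')]=\pi[x^i,y^i].
\]
Put $A_t\coloneqq\Ad_{\gamma_{u_1}(t)}$. For each $i$, the $\dim G+1$ homogeneous linear equations
\[
\int A_tv^i(t)\,\de t=0,\qquad\int\langle u_1,v^i\rangle=0
\]
have a nonzero solution of the form $v^i=\sum_hc_{ih}v^{ih}$. We rescale it so that $\pi\sum_hc_{ih}^2=a_i$, and we set $v\coloneqq\sum_iv^i$. Then $\int v=0$ and
\[
\int|u_1+v|^2-\int|u_1|^2=\int|v|^2\lesssim m\sigma.
\]
In particular, $\int\|v\|_\sigma\lesssim\sqrt m$.

Write $\End(u)=\exp(x)\End(u_1)$ and $\End(u_1+v)=\exp(y)\End(u_1)$, and expand $x$ and $y$ by Lemma~\ref{lem:calculus}. We get $\|x\|_\sigma\lesssim m$ and $x=\int u_2$ modulo $\g^3$. The linear term of $y$ vanishes, so $\|y\|_\sigma\lesssim m$. Since distinct loops are closed and run on disjoint intervals,
\[
y=\frac12\iint_{t<t'}[v(t),v(t')]=\sum_ia_i[x^i,y^i]\pmod{\g^3}.
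\]
Hence $x-y\in\g^3$, and Lemma~\ref{lem:calculus}(iv) provides $z$.
\end{proof}

The next lemma is the heart of the argument. The parameter $\rho$ measures how straight the curve is.

\begin{lemma}[Higher layers]\label{lem:higher}
Let $3\le k\le s$, $0<\delta\le\rho\le1$, and $\delta\tau\ge1$. Let $u$ be a control on $I$ with $u_j=0$ for $1<j<k$ and
\begin{equation}\label{eq:local}
\int_I\|u_1\|_\tau\le1,\qquad
\int_I\|u_k\|_\tau\le\delta^k,\qquad
\sum_{j>k}\int_I\|u_j\|_\tau\le\rho,\qquad
\exc(I)\le\rho^2\tau.
\end{equation}
Then a control with endpoint $\End(u)$ can be obtained from $v\coloneqq u-u_k$ by inserting $O(1)$ vectors $z$, each of one of the following types:
\begin{enumerate}[(a)]
\item $z\in V_k$ and $\|z\|_\tau\lesssim\delta^k$;
\item $z\in\g^{2k}$, $\|z\|_\tau\lesssim\delta^{2k}$, and $\|z_j\|_\tau\lesssim\rho\,\delta^{2k}$ for every even $j$.
\end{enumerate}
\end{lemma}

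\begin{proof}
\emph{Step 1: comparison with a line.} Let $\ell\coloneqq\int|u_1|\le\tau$ and $X\coloneqq\int u_1$. Reparametrize the curve on $[0,1]$ proportionally to the integral of $|u_1|+\rho^2\tau/|I|$. Then $|u_1|\le\ell+\rho^2\tau$, and so
\[
\int_0^1|u_1-X|^2=\int_0^1|u_1|^2-|X|^2\le\ell^2-|X|^2+\rho^2\tau\ell\le3\rho^2\tau^2.
\]
Hence $\int\|v-X\|_\tau\lesssim\rho$. With $A_t\coloneqq\Ad_{\gamma_v(t)}$ and $D\coloneqq\ad_X$, Lemma~\ref{lem:calculus}(iii) gives
\begin{equation}\label{eq:line}
\|D\|\lesssim1,\qquad\|A_t-e^{tD}\|\lesssim\rho.
\end{equation}
For a $V_k$-valued measure $\omega$ on $[0,1]$, define
\[
L(\omega)\coloneqq\int A_t\,\de\omega(t),\qquad
S(\omega)\coloneqq\frac12\iint_{t<t'}\big[e^{tD}\de\omega(t),e^{t'D}\de\omega(t')\big].
\]
Call $\omega$ \emph{simple} if it consists of $O(1)$ atoms, each of type (a).

\emph{Step 2: prescribing the quadratic term.} Let $(Y_a)$ be an orthogonal basis of $V_k$ with $\|Y_a\|_\tau=\delta^k$. A \emph{monomial} is a bracket $[D^pY_a,D^qY_b]$ with $0\le p,q\le s$; it is \emph{odd} if $p+q$ is odd. A \emph{bounded combination} is a linear combination with coefficients $O(1)$. We write $\xi\equiv\xi'$ if $\xi-\xi'$ is a bounded combination of the vectors $D^n\zeta$, where $0\le n\le s$ and $\zeta$ is an odd monomial.

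If $p+q$ is even and $p\ge1$, the Leibniz rule applied to the odd monomial $[D^{p-1}Y_a,D^qY_b]$ gives $[D^pY_a,D^qY_b]\equiv-[D^{p-1}Y_a,D^{q+1}Y_b]$. We can thus make the two powers equal, and antisymmetry yields
\begin{equation}\label{eq:diagonal}
[D^pY_a,D^qY_a]\equiv0\quad\text{for all }p,q,a.
\end{equation}
By the invertibility of Vandermonde matrices, for $0\le p\le s$ the interior of every interval $J\subseteq[0,1]$ with $|J|\gtrsim1$ carries a real measure $\nu$, with $s+1$ equally spaced atoms of size $O(1)$, such that
\begin{equation}\label{eq:vandermonde}
\int e^{tD}\,\de\nu(t)=D^p.
\end{equation}

We claim that for every such $J$ and every bounded combination $\xi$ of monomials, there is a simple measure $\omega$ supported in $J$ with
\begin{equation}\label{eq:null}
\int e^{tD}\,\de\omega(t)=0,\qquad S(\omega)\equiv\xi.
\end{equation}
Note that $S$ is additive on measures that are supported in disjoint intervals and satisfy the first condition. We may therefore subdivide $J$ and assume that $\xi=[P,P']$, where $P=cD^pY_a$, $P'=D^qY_b$, and $c=O(1)$. By \eqref{eq:vandermonde}, four consecutive subintervals of $J$ carry simple measures for which the integral of $e^{tD}$ equals $P$, $P'$, $-P$, $-P'$, respectively, and each of which takes values in $\R Y_a$ or in $\R Y_b$. Each of them has $S\equiv0$ by \eqref{eq:diagonal}. For their sum, the mixed terms of $S$ add up to $[P,P']$. This proves the claim.

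\emph{Step 3: matching the linear term.} Let $\omega_0\coloneqq u_k(t)\,\de t$ and $N\coloneqq\dim G+1$. The vector $L(\omega_0)$ lies in the convex hull of the compact set
\[
\{A_ty\ :\ t\in[0,1],\ y\in V_k,\ \|y\|_\tau\le\delta^k\}.
\]
By Carath\'eodory's theorem, $L(\omega_0)=L(\omega_*)$ for a simple measure $\omega_*$ with at most $N$ atoms. Choose disjoint intervals $J_1,\dots,J_N$ of length $\gtrsim1$ that avoid these atoms. The vector $\xi\coloneqq S(\omega_0)-S(\omega_*)$ is a bounded combination of monomials, so each $J_i$ carries a simple measure $\omega_i$ satisfying \eqref{eq:null}. Since $N>\dim G$, there are real numbers $c_i$ with $\sum_{i=1}^Nc_iL(\omega_i)=0$ and $\sum_{i=1}^Nc_i^2=1$. The simple measure $\omega\coloneqq\omega_*+\sum_{i=1}^Nc_i\omega_i$ then satisfies
\begin{equation}\label{eq:matched}
L(\omega)=L(\omega_0),\qquad S(\omega)=S(\omega_*)+\sum_{i=1}^Nc_i^2S(\omega_i)\equiv S(\omega_0).
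\end{equation}
The mixed terms vanish here because of the first condition in \eqref{eq:null}.

\emph{Step 4: the insertions.} By \eqref{eq:matched} and \eqref{eq:vandermonde}, we have
\[
S(\omega_0)-S(\omega)=\int e^{tD}\,\de\chi(t)
\]
for a measure $\chi$ with $O(1)$ atoms, each a bounded combination of odd monomials. These atoms are of type (b), by \eqref{eq:graded} and because $\tau^{-1}\le\delta\le\rho$.

Insert the atoms of $\omega$ and $\chi$ in $v$, at their respective times. Write the resulting endpoint as $\exp(y)\End(v)$, and write $\End(u)=\exp(x)\End(v)$. Lemma~\ref{lem:calculus} and \eqref{eq:line} give
\[
x=L(\omega_0)+S(\omega_0)+R,\qquad y=L(\omega)+S(\omega)+\int e^{tD}\,\de\chi(t)+R',
\]
where $R,R'\in\g^{2k}$ and $\|R\|_\tau+\|R'\|_\tau\lesssim\rho\delta^{2k}+\delta^{3k}\lesssim\rho\delta^{2k}$. Thus $x-y=R-R'$. By Lemma~\ref{lem:calculus}(iv), one more insertion of type (b), at the very beginning of the control, produces the endpoint $\End(u)$.
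\end{proof}

\subsection{Removing the vertical part of a curve}
We now apply Lemma~\ref{lem:higher} to all layers, at increasing scales.

\begin{proposition}\label{prop:layers}
Let $(\vartheta_k,\eps_k)$ be the coarse or the sharp system. Let $0<\delta\le1$ and $r\delta^{\vartheta_3}\ge1$, and put $\tau_k\coloneqq r\delta^{\vartheta_k-1}$. Let $u$ be a control such that
\[
\int|u_1|\lesssim r,\qquad u_2=0,\qquad\int|u_j|\lesssim r\delta^j\tau_3^{j-1}\quad(j\ge3).
\]
Assume moreover that
\begin{enumerate}
\item[$(*)$] for each $3\le k\le s$, the domain of $u$ has a partition into $O(r/\tau_k)$ intervals whose excesses add up to $O(\delta^{2\eps_k}r)$.
\end{enumerate}
Then $d_\infty(e,\End(u))\le\int|u_1|+O(\delta r)$.
\end{proposition}

Note that $1/\delta\le\tau_3\le\dots\le\tau_s\le r$, and that $(*)$ is automatic for those $k$ with $\eps_k=0$.

\begin{proof}
We modify $u$ in stages $k=3,\dots,s$. Each stage preserves the endpoint and condition $(*)$, and increases $\int|u_1|$ by $O(\delta r)$. At the beginning of stage $k$ we shall have
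\begin{equation}\label{eq:invariant}
u_j=0\quad(1<j<k),\qquad
\int|u_j|\lesssim r\min\big\{\delta^j\tau_j^{j-1},\ \delta\tau_k^{j-1}\big\}\quad(j\ge k).
\end{equation}
For $k=3$ this follows from the hypotheses.

Assume \eqref{eq:invariant}, and put $\tau\coloneqq\tau_k$ and $\rho\coloneqq\delta^{\eps_k}\ge\delta$. Each of the four quantities in \eqref{eq:local} is a nonnegative, continuous, superadditive function of the interval. An interval on which such a function has value $F$ can be cut into at most $1+F/h$ pieces on which it is at most $h$, and further cuts preserve this bound. By \eqref{eq:invariant}, we can therefore refine the partition in $(*)$ to one with $O(r/\tau)$ intervals, each satisfying \eqref{eq:local}. We apply Lemma~\ref{lem:higher} on every interval.

A vector $z$ of type (a) has $|z|\lesssim(\delta\tau)^k$. By \eqref{eq:guivarch}, we can replace its insertion by a $V$-valued control of length $O(\delta\tau)$ with endpoint $\exp z$. The total length added is $O(\delta r)$. Each added piece has integral zero, so the total excess of each partition in $(*)$ grows by $O(\delta r)$. Since all $\eps_i$ are at most $1/2$, condition $(*)$ persists.

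The new control has no component in $V_k$. The vectors of type (b) only affect the layers $j\ge2k$. They increase $\int|u_j|$ by
\[
O\big(r\delta^{2k}\tau_k^{j-1}\big)\quad\text{if $j$ is odd},\qquad
O\big(r\delta^{2k+\eps_k}\tau_k^{j-1}\big)\quad\text{if $j$ is even}.
\]
As $(\tau_k/\tau_j)^{j-1}=\delta^{(j-1)(\vartheta_k-\vartheta_j)}$, both amounts are $O(r\delta^j\tau_j^{j-1})$ by Lemma~\ref{lem:exponents}(ii). They are also $O(r\delta\tau_{k+1}^{j-1})$. Hence \eqref{eq:invariant} holds for $k+1$. After stage $s$ the control takes values in $V$, and the statement follows.
\end{proof}

\begin{proposition}\label{prop:key}
Let $\vartheta=\theta+1/3$ or $\vartheta=\theta$. Let $0<\delta\le1$ and $\sigma\coloneqq r\delta^\vartheta\ge1$. Let $u$ be a control on $[0,r]$, put $w\coloneqq u-u_1$ and $p\coloneqq\End(u)$, and assume that
\begin{equation}\label{eq:keyhyp}
|u_1|\le1\ \text{ and }\ \sigma\|w\|_\sigma\lesssim1\quad\text{a.e.},\qquad\int_0^r\sigma\|w\|_\sigma\lesssim\delta r.
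\end{equation}
If $\vartheta=\theta$, assume also that $d_\infty(e,p)\ge r$. Then
\[
d_\infty(e,p)\le\frac12\int_0^r\big(1+|u_1|^2\big)+O(\delta r).
\]
\end{proposition}

\begin{proof}
We use the coarse system if $\vartheta=\theta+1/3$, and the sharp system if $\vartheta=\theta$. In both cases $\vartheta=\vartheta_3$ and $\sigma=\delta\tau_3$.

Cut $[0,r]$ into $\lfloor r/\sigma\rfloor$ equal \emph{cells}, and apply Lemma~\ref{lem:second} on each of them. The corresponding numbers $m$ add up to $O(\delta r/\sigma)$. On each cell, replace $u$ by $u_1+v$ and insert $z$ at the beginning. We obtain a control $u'$ with endpoint $p$ such that $u'_2=0$,
\begin{equation}\label{eq:newlength}
\int|u_1'|=\int_0^r|u_1+v|\le\frac12\int_0^r\big(1+|u_1+v|^2\big)\le\frac12\int_0^r\big(1+|u_1|^2\big)+O(\delta r),
\end{equation}
and $\int|u'_j|\lesssim r\delta\sigma^{j-1}=r\delta^j\tau_3^{j-1}$ for $j\ge3$. By Proposition~\ref{prop:layers}, it remains to check $(*)$ for $u'$. This is automatic for the coarse system, so the case $\vartheta=\theta+1/3$ is proved.

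Let now $\vartheta=\theta$. Fix $k$ and put $\tau\coloneqq\tau_k\in[\sigma,r]$. Group the cells into intervals $I$ with $\tau\le|I|\le4\tau$, and define a control $\bar u$ on $[0,r]$ by
\[
\bar u\coloneqq|I|^{-1}\log\End(u|_I)\quad\text{on }I.
\]
Its endpoint is $p$, and on each $I$ its component $\bar u_1$ is the mean of $u_1$. Since $\tau\|w\|_\tau\le\sigma\|w\|_\sigma\lesssim1$, we have $\int_I\|u\|_\tau\lesssim1$, and Lemma~\ref{lem:calculus}(ii) gives $\tau\|\bar u\|_\tau\lesssim1$. Set
\[
\bar\delta\coloneqq(\tau/r)^{1/(\theta+4/3)},\qquad\bar\sigma\coloneqq r\bar\delta^{\,\theta+1/3}=\tau/\bar\delta.
\]
As $\bar w\coloneqq\bar u-\bar u_1$ takes values in $\g^2$, we get $\bar\sigma\|\bar w\|_{\bar\sigma}\le\bar\delta\,\tau\|\bar w\|_\tau\lesssim\bar\delta$. The case already proved therefore applies to $\bar u$, with parameter $\bar\delta$, and yields
\[
r\le d_\infty(e,p)\le\frac12\int_0^r\big(1+|\bar u_1|^2\big)+O(\bar\delta r).
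\]
Consequently,
\[
\sum_I\Big|\int_Iu_1\Big|=\int_0^r|\bar u_1|\ge\int_0^r|\bar u_1|^2\ge r-O(\bar\delta r).
\]
The perturbation $v$ has integral zero on each cell, and $\int|u_1'|\le r+O(\delta r)$ by \eqref{eq:newlength}. Hence the partition for $u'$ that corresponds to the intervals $I$ has total excess $O((\delta+\bar\delta)r)$. By Lemma~\ref{lem:exponents}(iii), we have $\bar\delta=\delta^{(\theta_k-1)/(\theta+4/3)}\le\delta^{2\eps_k}$. This proves $(*)$.
\end{proof}

\subsection{Proof of the upper bounds}
By left-invariance, it is enough to estimate distances from $e$, and we may disregard bounded sets. We shall use that $\sigma\|w\|_\sigma\lesssim|w|/\sigma$ for $w\in\g^2$ and $\sigma\ge1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $r\coloneqq d(e,p)\ge1$, and let $u=u_1+w$ be the control of a unit-speed $d$-minimizing curve from $e$ to $p$. Then $|u_1|^2+|w|^2=1$ and $d_\infty(e,p)\ge r$. Define
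\[
\eta\coloneqq\frac1r\int_0^r|w|^2,\qquad
\delta_0\coloneqq r^{-2/(2\theta+1)},\qquad
M\coloneqq\max\{1,\eta/\delta_0\},\qquad
\delta\coloneqq\delta_0M^{1/(2\theta+2)}.
\]
We have $\delta\le\delta_0M\le1$ and $\sigma\coloneqq r\delta^\theta\ge\delta_0^{-1/2}\ge1$. Moreover, $\delta\sigma=\sqrt{\delta_0M}\ge\sqrt\eta$, so that $\int|w|\le r\sqrt\eta\le\delta\sigma r$. Thus \eqref{eq:keyhyp} holds, and Proposition~\ref{prop:key} gives
\[
0\le d_\infty(e,p)-r\le-\tfrac12\eta r+C\delta_0M^{1/(2\theta+2)}r.
\]
It follows that $M\le\max\{1,2CM^{1/(2\theta+2)}\}$, and hence $M\lesssim1$. Since $\delta_0r=r^\alpha$, we conclude that
\begin{equation}\label{eq:drift}
d_\infty(e,p)-d(e,p)\lesssim r^\alpha\qquad\text{and}\qquad\int_0^r|w|^2\lesssim r^\alpha.
\end{equation}
The first estimate is the statement. The second will be used in Section~\ref{sec:GH}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:pairs}]
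We keep the notation $V$, $|\cdot|$, and $d_\infty$ for the objects associated with $d$. Let $r\coloneqq d'(e,p)\ge1$, and let $u=u_1+w$ be the control of a unit-speed $d'$-minimizing curve from $e$ to $p$. Then $|w|\lesssim1$, and $|u_1|\le1$ because the abelianization norms agree. For $\delta\coloneqq r^{-1/(\theta+1)}$ we have $\sigma=r\delta^\theta=1/\delta$, so \eqref{eq:keyhyp} holds. Either $d_\infty(e,p)<r$, or Proposition~\ref{prop:key} applies. In both cases
\[
d(e,p)\le d_\infty(e,p)\le r+O\big(r^{\theta/(\theta+1)}\big).
\]
We conclude by exchanging the roles of $d$ and $d'$.
\end{proof}

\section{Consequences, examples, and sharpness}\label{sec:sharp}

\subsection{Volume growth}

\begin{corollary}\label{cor:volume}
In the setting of Theorem~\ref{thm:main}(i), assume that $G$ is stratifiable, with homogeneous dimension $Q$, and fix a Haar measure $\vol$. Then there is $C>0$ such that
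\[
\vol(B(r))=Cr^Q+O\big(r^{Q-1/(\theta+1)}\big)\quad\text{as }r\to\infty.
\]
If $d_\infty$ is a Carnot metric, the error term is $O(r^{Q-2/(2\theta+1)})$.
\end{corollary}

\begin{proof}
Equip the first layer of a stratification with the abelianization norm of $d$. This defines a Carnot metric $d'$ asymptotic to $d$, whose balls satisfy $\vol(B'(r))=Cr^Q$. By Theorem~\ref{thm:pairs}, we have $B'(r-O(r^a))\subseteq B(r)\subseteq B'(r+O(r^a))$ with $a=\theta/(\theta+1)$. If $d_\infty$ is a Carnot metric, we take $d'=d_\infty$ and $a=\alpha$ instead.
\end{proof}

\subsection{Sharpness in free Carnot groups}
Let $\F$ be the free nilpotent Lie group of step $s$ with generators $X_0,X_1,X_2$, and put $Y\coloneqq[X_1,X_2]$. Let $d_\infty$ be the Carnot metric for which the generators are orthonormal. We also consider the $3$-step Carnot group $H$ whose Lie algebra has a basis $X_0,X_1,X_2,Y,W,Z$ with nonzero brackets
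\begin{equation}\label{eq:H}
[X_1,X_2]=Y,\qquad[X_1,X_0]=W,\qquad[X_1,W]=Z,
\end{equation}
and we define $d_\infty$ on $H$ in the same way. All our lower bounds rest on the following estimate.

\begin{proposition}\label{prop:cusp}
There is $c>0$ such that, in $\F$, for all small $\mu>0$,
\[
d_\infty\big(e,\exp(X_0+\mu Y)\big)\ge1+c\,\mu^{1/(\theta+1)}.
\]
The same holds in $H$, with $\theta=1$.
\end{proposition}

We prepare the proof. Let $a_0X_0+a_1X_1+a_2X_2$ be the control of a unit-speed minimizing curve $\gamma\colon[0,T]\to\F$ from $e$ to $\exp(X_0+\mu Y)$, and put $b\coloneqq1-a_0$. Since $\int a_0=1$ and $a_0^2+a_1^2+a_2^2=1$, we have
\begin{equation}\label{eq:b}
0\le b\le2,\qquad\int_0^Tb=T-1,\qquad a_2^2\le2b.
\end{equation}
Following the maximizers in \eqref{eq:recursion}, choose odd integers $3=k_0<\dots<k_n\le s$ with $k_{i+1}>2k_i$ and
\begin{equation}\label{eq:chain}
(k_{i+1}-1)(\theta_{k_i}-\theta_{k_{i+1}})=k_{i+1}-2k_i,\qquad\theta_{k_n}=1.
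\end{equation}
Put $l_i\coloneqq(k_{i+1}-1)/2\ge k_i$ for $i<n$. Given $\lambda\ge\mu$, define functions $g_j$ on $[0,T]$ by $g_j(0)=0$ and
\begin{equation}\label{eq:system}
\begin{aligned}
\dot g_1&=a_1,&\qquad\dot g_{j+1}&=g_j\,a_0&&(i<n,\ k_i\le j<l_i),\\
\dot g_3&=(g_1^2+\lambda\mu)a_0-\lambda g_1a_2,&\qquad\dot g_{k_{i+1}}&=g_{l_i}^2\,a_0&&(i<n).
\end{aligned}
\end{equation}
Only the indices that appear in \eqref{eq:system} are used.

\begin{lemma}\label{lem:return}
We have $g_j(T)=0$ for every $j$.
\end{lemma}

\begin{proof}
Write \eqref{eq:system} as $\dot g=\sum_ia_i\widehat X_i(g)$, with polynomial vector fields $\widehat X_i$. Give the variable $g_j$ weight $j$, and let $\mathcal P$ be the space of polynomials of weighted degree at most $s$. Each $\widehat X_i$ lowers the weighted degree, so any product of $s+1$ of them vanishes on $\mathcal P$. Hence $X_i\mapsto\widehat X_i$ integrates to a representation $\Pi$ of $\F$ on $\mathcal P$.

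Let $E_t\in\mathcal P^*$ be evaluation at $g(t)$. Then $\dot E_t=E_t\circ\sum_ia_i\widehat X_i$, so $E_t=E_0\circ\Pi(\gamma(t))$. Since $[\widehat X_1,\widehat X_2]=-\lambda\partial_{g_3}$, the vector field $\widehat X_0+\mu[\widehat X_1,\widehat X_2]$ vanishes at the origin. Therefore $E_T=E_0\circ\Pi(\exp(X_0+\mu Y))=E_0$.
\end{proof}

For $s=3$ we have $n=0$, and the vector fields are
\[
\widehat X_0=(g_1^2+\lambda\mu)\partial_{g_3},\qquad\widehat X_1=\partial_{g_1},\qquad\widehat X_2=-\lambda g_1\partial_{g_3}.
\]
They satisfy the relations of the Lie algebra \eqref{eq:H}. Thus Lemma~\ref{lem:return}, and the whole proof below, applies to $H$ as well.

The next lemma limits what a curve can achieve by moving backwards for a short time.

\begin{lemma}\label{lem:absorb}
There are $K,K'\ge1$, depending only on $s$, with the following property. If $\sigma\ge\lambda$ and $I\subseteq[0,T]$ is an interval with $\int_Ib\le\sigma$ and $|I|\ge K\sigma$, then
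\[
\int_I|g_j|^pa_0\ge\frac12\int_I|g_j|^p-K'\sigma^{pj+1}\quad\text{for all $j$ and }p\in\{1,2\}.
\]
\end{lemma}

\begin{proof}
We first find $\eta>0$ such that
\begin{equation}\label{eq:mean}
\sup_J|g_j|\lesssim\frac1{|J|}\int_J|g_j|+|J|^j
\quad\text{whenever }|J|\ge\lambda\text{ and }\int_Jb\le\eta|J|.
\end{equation}
The system \eqref{eq:system} keeps its form when we divide $t,\lambda,\mu$ by $|J|$ and $g_j$ by $|J|^j$. We may thus assume that $|J|=1$ and $\mu\le\lambda\le1$. Let $\|\cdot\|$ be the supremum norm on $J$. Let $\bar g$ solve \eqref{eq:system} with $(a_0,a_1,a_2)=(1,0,0)$ and agree with $g$ at the left endpoint of $J$. The $\bar g_j$ are polynomials of degree at most $s$.

We claim that for every $\eps>0$ there are $\eta>0$ and $C_\eps$ such that $\int_Jb\le\eta$ implies
\begin{equation}\label{eq:polynomial}
\|g_j-\bar g_j\|\le\eps\|\bar g_j\|+C_\eps.
\end{equation}
This is clear for $j=1$. For $j>1$, let $h$ be the variable preceding $g_j$. Then $\dot g_j=h^qa_0+f$ and $\dot{\bar g}_j=\bar h^q+\bar f$, with $q\in\{1,2\}$. Here $f=\bar f=0$ unless $j=3$, in which case $q=2$, $\bar f=\lambda\mu\ge0$, and $|f-\bar f|\le2+|h|$. Hence
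\[
\|g_j-\bar g_j\|\le\|h^q-\bar h^q\|+\eta\|h\|^q+\|f-\bar f\|.
\]
Given $\eps'>0$, the claim for $h$ and Young's inequality bound the right-hand side by $\eps'\|\bar h\|^q+C_{\eps'}$, provided that $\eta$ is small. Moreover, $\|\bar h\|^q\le\|\dot{\bar g}_j\|\lesssim\|\bar g_j\|$, since the degree of $\bar g_j$ is bounded. This proves \eqref{eq:polynomial} by induction. For polynomials of bounded degree we also have $\|\bar g_j\|\lesssim\int_J|\bar g_j|$, so \eqref{eq:polynomial} with a small $\eps$ gives \eqref{eq:mean}.

Now let $K\ge\max\{1,1/\eta\}$. Every point of $I$ lies in an interval $J\subseteq I$ of length $K\sigma$, and \eqref{eq:mean} applies to $J$. Therefore
\[
\int_I|g_j|^pb\le\sigma\sup_I|g_j|^p\le\frac CK\int_I|g_j|^p+C\sigma(K\sigma)^{pj},
\]
with $C$ independent of $K$. It remains to take $K\ge2C$ and recall that $a_0=1-b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cusp}]
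Suppose that $T-1=o(\mu^{1/(\theta+1)})$ along a sequence $\mu\to0$. All objects below depend on the term of this sequence, and $x\gg y$ means that $x/y\to+\infty$. Set
\[
\delta\coloneqq\max\{T-1,\mu^{1/\theta}\},\qquad
\tau_i\coloneqq\delta^{\theta_{k_i}-1},\qquad
\sigma_i\coloneqq\delta\tau_i,\qquad
\lambda\coloneqq\sigma_0=\delta^\theta.
\]
Then $\delta\to0$, $\mu\le\lambda\le\sigma_i$, and $\mu\gg\delta^{\theta+1}=\delta\sigma_0$.

An \emph{$i$-interval} is a sequence of intervals $I\subseteq[0,T]$ with $|I|\asymp\tau_i$ and $\int_Ib=O(\sigma_i)$. Lemma~\ref{lem:absorb} eventually applies to it, with $\sigma$ a constant multiple of $\sigma_i$. An estimate of the form $\gg$ that holds for all $i$-intervals is uniform over those with given implicit constants, as one sees by choosing a worst interval in each term of the sequence. We prove by induction on $i$ that
\begin{equation}\label{eq:growth}
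\text{the increment of $g_{k_i}$ over every $i$-interval is }\gg\sigma_i^{k_i}.
\end{equation}
Since $\tau_n=1$ and $\sigma_n=\delta$, the interval $[0,T]$ is an $n$-interval by \eqref{eq:b}. Thus \eqref{eq:growth} for $i=n$ contradicts Lemma~\ref{lem:return}.

Let $I$ be a $0$-interval. By \eqref{eq:b}, we have $\lambda|g_1a_2|\le\frac12g_1^2+\lambda^2b$. Together with Lemma~\ref{lem:absorb} for $g_1^2$, this shows that the increment of $g_3$ over $I$ is at least
\[
\lambda\mu\big(|I|-O(\sigma_0)\big)-O(\sigma_0^3).
\]
Since $\lambda\mu\tau_0\gg\sigma_0^3$, we obtain \eqref{eq:growth} for $i=0$.

Assume \eqref{eq:growth} for some $i<n$, and put $h_j\coloneqq\sigma_i^{k_i}\tau_i^{j-k_i}\ge\sigma_i^j$ for $k_i\le j\le l_i$. Suppose that $I$ is an $i$-interval such that, for one choice of sign, the increments of $\pm g_j$ over all $i$-intervals contained in $I$ are $\gg h_j$. For $j=k_i$, every $i$-interval has this property. Let $J$ be the last quarter of $I$ if $\pm g_j\ge0$ at the midpoint of $I$, and the first quarter otherwise. Then $g_j$ has constant sign on $J$, and $\min_J|g_j|\gg h_j$. If $j<l_i$, Lemma~\ref{lem:absorb} with $p=1$ shows that, for a suitable sign, the increments of $\pm g_{j+1}$ over all $i$-intervals contained in $J$ are $\gg h_j\tau_i=h_{j+1}$. We can therefore iterate up to $j=l_i$, and we find that
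\begin{equation}\label{eq:square}
\int_Ig_{l_i}^2\gg\tau_ih_{l_i}^2\quad\text{for every $i$-interval }I.
\end{equation}

Now let $I$ be an $(i+1)$-interval, and cut it into $\lceil\tau_{i+1}/\tau_i\rceil$ equal pieces. On at least half of them the integral of $b$ is at most twice its average value, and hence is $O(\sigma_i)$. Adding \eqref{eq:square} over these pieces and using \eqref{eq:chain}, we get
\[
\int_Ig_{l_i}^2\gg\tau_{i+1}h_{l_i}^2=\tau_{i+1}\,\delta^{2k_i}\tau_i^{k_{i+1}-1}=\sigma_{i+1}^{k_{i+1}}.
\]
Since $2l_i+1=k_{i+1}$, Lemma~\ref{lem:absorb} with $p=2$ gives \eqref{eq:growth} for $i+1$.
\end{proof}

By homogeneity, Proposition~\ref{prop:cusp} says that
\begin{equation}\label{eq:cusp}
d_\infty\big(e,\exp(rX_0+r^2\mu Y)\big)\ge r+cr\mu^{1/(\theta+1)}\quad\text{for all $r>0$ and all small }\mu>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $d$ be a left-invariant Riemannian metric on $\F$ for which $X_0,X_1,X_2$ are orthonormal and orthogonal to the derived algebra, and $|Y|=1$. Its canonical asymptotic metric is $d_\infty$. Fix $\eps>0$, and take
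\[
\mu\coloneqq\eps\,r^{-(2\theta+2)/(2\theta+1)},\qquad p\coloneqq\exp(rX_0+r^2\mu Y).
\]
Projecting to the abelianization, and following the one-parameter subgroup through $p$, we see that
\[
r\le d(e,p)\le r\sqrt{1+r^2\mu^2}\le r+\eps^2r^\alpha.
\]
By \eqref{eq:cusp}, we have $d_\infty(e,p)\ge r+c\eps^{1/(\theta+1)}r^\alpha$ for large $r$. The statement follows by taking $\eps$ small.
\end{proof}

\begin{proof}[Proof of the sharpness in Theorem~\ref{thm:pairs}]
Let $d'$ be the Carnot metric on $\F$ with orthonormal generators $X_0+Y,X_1,X_2$. It has the same abelianization norm as $d_\infty$, so the two metrics are asymptotic. For $p=\exp(r(X_0+Y))$ we have $d'(e,p)=r$. On the other hand, \eqref{eq:cusp} with $\mu=1/r$ gives $d_\infty(e,p)\ge r+cr^{\theta/(\theta+1)}$ for large $r$.
\end{proof}

\subsection{Rate of convergence to the asymptotic cone in step 3}\label{sec:GH}
Let $d$ be the left-invariant Riemannian metric on $H$ for which the basis in \eqref{eq:H} is orthonormal. Its canonical asymptotic metric is the Carnot metric $d_\infty$, whose dilations we denote by $\dil_t$. Here $\theta=1$ and $\alpha=1/3$. We shall see that distant points detect a displacement in the central direction $Y$ in the metric $d_\infty$, but hardly do so in the metric $d$.

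\begin{proof}[Proof of Theorem~\ref{thm:GH}]
By Theorem~\ref{thm:main}(i), the two metrics differ by $O(r^{1/3})$ on $B(r)$, and $B_\infty(r)\subseteq B(r)\subseteq B_\infty(r+O(r^{1/3}))$. After rescaling, this gives the upper bound.

If the lower bound failed, or if there were a rough isometry, then along a sequence $r\to\infty$ there would be maps $F_r\colon B_\infty(r)\to H$ with
\begin{equation}\label{eq:distortion}
\sup_{x,y}\big|d(F_r(x),F_r(y))-d_\infty(x,y)\big|=o(r^{1/3}).
\end{equation}
After a left translation, $F_r(e)=e$. Fix $0<\eps<1$, and put $R\coloneqq\eps r^{1/3}$ and $q\coloneqq\exp(R^2Y)$.

We first locate $F_r(q)$. By \eqref{eq:distortion} and Theorem~\ref{thm:main}(i), the maps $\dil_{1/R}\circ F_r\circ\dil_R$ distort $d_\infty$ by $o(1)$ on bounded sets. A subsequence therefore converges, uniformly on bounded sets, to an isometric embedding $\varphi$ of $(H,d_\infty)$ into itself that fixes $e$. It is onto, because it maps each compact ball centered at $e$ isometrically into itself. An isometry of a connected nilpotent metric Lie group that fixes $e$ is an automorphism \cite[Theorem~1.2]{KL}. The differential of $\varphi$ preserves $V_1$, hence $V_2$, and hence the intersection of $V_2$ with the center, which is $\R Y$. As $\varphi$ is an isometry, $\varphi(\exp Y)=\exp(\pm Y)$. Thus
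\[
d(F_r(q),q')=o(R),\qquad\text{where }q'\coloneqq\exp(\pm R^2Y).
\]

Let $a\coloneqq\exp(-rX_0)$ and $a'\coloneqq F_r(a)$. We have $d_\infty(a,e)=r$. Since $Y$ is central, \eqref{eq:cusp} with $\mu=R^2/r^2$ gives $d_\infty(a,q)\ge r+cR$. By \eqref{eq:distortion},
\begin{equation}\label{eq:detect}
d(a',q')-d(a',e)\ge cR-o(R).
\end{equation}
Now let $u=u_1+w$ be the control of a unit-speed $d$-minimizing curve from $a'$ to $e$, and let $\ell=r+o(R)$ be its length. By \eqref{eq:drift} and the Cauchy--Schwarz inequality, $\int|w|\lesssim\ell^{2/3}$. The control $u\pm R^2Y/\ell$ joins $a'$ to $q'$, again because $Y$ is central. Hence
\[
d(a',q')\le\frac12\int_0^\ell\Big(1+\Big|u\pm\frac{R^2}\ell Y\Big|^2\Big)
\le\ell+\frac{R^2}\ell\int_0^\ell|w|+\frac{R^4}{2\ell}
\le d(a',e)+C\eps R
\]
for large $r$, with $C$ independent of $\eps$. For $\eps<c/C$, this contradicts \eqref{eq:detect}.
\end{proof}

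\end{document}
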